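\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Bl}{Bl}
\DeclareMathOperator{\Fut}{Fut}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\newcommand{\dint}{\mathrm{d}}
\newcommand{\DHm}{\mathrm{DH}}
\newcommand{\bbA}{\mathbb{A}}
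\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm m}}
\newcommand{\fF}{\mathfrak{F}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}

\title{Projective moduli of Kähler-Ricci solitons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct projective moduli spaces of Fano varieties with Kähler-Ricci solitons.
More generally, for any torus and any positive continuous weight, the weighted K-semistable Fano varieties with a given Hilbert function have a projective good moduli space.
The exponential weight of a soliton can be replaced by a polynomial with rational coefficients without changing this space.
The proof rests on a boundedness result for the degenerations that compute quantized stability thresholds.
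It uses neither higher rank finite generation nor $\Theta$-stratifications, and so also gives a new construction of the moduli space of Kähler-Einstein Fano varieties.
\end{abstract}

\maketitle

\section{Introduction}

Which Fano varieties fit into a projective moduli space?
Those with a Kähler-Einstein metric do.
What about those which only carry a substitute, such as a Kähler-Ricci soliton?
Does it matter that the soliton vector field may be irrational?
This last concern is raised by Delcroix in \cite{Del19}, and the moduli problem for solitons is recorded in \cite{Del24}.
We solve it here, for solitons and for all their weighted relatives at once.

We first fix the terms.
A \emph{$T$-Fano variety} is a complex projective klt variety $X$ with $-K_X$ ample, equipped with a faithful action of a torus $T$.
The canonical lift of the action splits $R_k=H^0(X,-kK_X)$ into weight spaces $R_{k,\alpha}$.
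The \emph{Hilbert function} $h(k,\alpha)=\dim R_{k,\alpha}$ is constant in families.
It determines the moment polytope $P$ and the Duistermaat-Heckman probability measure $\DHm$ on $P$.
A \emph{weight} is a continuous function $g:P\to\bbR_{>0}$.
A \emph{$g$-soliton} is a Kähler metric $\omega\in c_1(X)$, with moment map $\mu_\omega$, such that
\[ \Ric(\omega)-\sqrt{-1}\partial\bar\partial\log g(\mu_\omega)=\omega, \]
in the weak sense if $X$ is singular.
Constant, exponential and affine weights give Kähler-Einstein metrics, Kähler-Ricci solitons and Mabuchi metrics respectively.
For smooth $g$, a $g$-soliton exists if and only if $X$ is $g$-polystable, an algebraic condition recalled in Section~\ref{sec_bounded}.
This is the combination of \cite{HL23} and \cite{BLXZ23}, see \cite[Theorems~1.17 and~1.21]{Li21}.

\begin{thm}\label{thm_KRS}
Fix $T$ and $h$.
The isomorphism classes of $T$-Fano varieties with Hilbert function $h$ which admit a Kähler-Ricci soliton, with vector field in the Lie algebra of $T$, are the complex points of a projective moduli scheme.
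The smooth ones form an open subscheme.
\end{thm}

Every Fano variety has a canonical degeneration to a soliton \cite{HL24,BLXZ23}.
So every Fano variety, including the K-unstable manifolds without solitons of \cite{Del19}, determines a point in one of these projective schemes.
Theorem~\ref{thm_KRS} is a special case of our main result.

\begin{thm}\label{thm_main}
Fix $T$, $h$ and any weight $g$.
The $g$-semistable $T$-Fano varieties with Hilbert function $h$ form an algebraic stack $\fM_g$ of finite type.
It has a good moduli space $M_g$, whose complex points are the $g$-polystable varieties.
The space $M_g$ is a projective scheme, and the weighted CM class descends to an ample $\bbR$-line bundle on it.
\end{thm}

For smooth solitons, Inoue constructed a Hausdorff complex analytic moduli space \cite{Ino}.
For exponential weights, the stack was shown to be of finite type in \cite{BLXZ23}, and polystable degenerations were shown to be unique in \cite{HL24}.
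Miao and Wang studied examples in dimension three \cite{MW}.
Odaka built proper moduli spaces of Calabi-Yau cones \cite{Oda1}, and reduced properness for solitons to a finite generation problem \cite{Oda2}.
To our knowledge, properness and projectivity were open for solitons, and no moduli space was available for general weights.

For $g=1$ and trivial $T$, Theorem~\ref{thm_main} is the K-moduli theorem, see \cite{Xu}.
The algebraic proofs of its properness and projectivity known to us \cite{BHLX,XZ,LXZ,Oda1} depend on finite generation for valuations of higher rank.
Ours involves only divisorial valuations.
The key is Proposition~\ref{prop_key}: the degenerations defined by divisors computing the quantized thresholds $\delta_m$ stay in one bounded family as $m\to\infty$.
Stability is then decided by a finite list of test configurations, and semistable limits are found by minimizing a linear function on finitely many polyhedra.

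With moduli in mind, Delcroix asked whether a Fano manifold admits a Kähler-Ricci soliton if and only if it admits a multiplier Hermitian structure of polynomial type \cite[Question~1.1]{Del19}.
By this we mean a $g$-soliton where $g$ is a log-concave polynomial in one linear form.
If all polynomials are allowed, such a replacement is possible for a whole moduli space at once.

\begin{thm}\label{thm_walls}
Fix $T$, $h$ and $b>0$.
There are finitely many signed measures $\mu_i$ on $P$, with rational moments, such that for weights $g\geq b\int g\,\dint\DHm$ the stack $\fM_g$ depends only on the signs (positive, zero or negative) of the numbers $\int g\,\dint\mu_i$.
For every weight $g$ there is a polynomial weight $g'$ with rational coefficients such that $\fM_{g'}=\fM_g$.
\end{thm}

The question as it was asked has a negative answer.
We check in Proposition~\ref{prop_example} that the blow-up of the quadric $Q^5$ along a linear subquadric $Q^3$ has a multiplier Hermitian structure of polynomial type and no Kähler-Ricci soliton.

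Several of our tools are borrowed.
Basis divisors come from \cite{FO}, and their weighted version from \cite{RTZ}.
Bases compatible with two filtrations are used in \cite{BX,AZ,LXZ}, and are lifted from a central fiber in \cite{BLZ}.
Our boundedness lemma is a finite level variant of Jiang's theorem \cite{Jia}.
The construction of the good moduli space follows the plan of \cite{BX,ABHX}.
The idea of minimizing the CM degree goes back to \cite{LX,WX}.
For positivity we use Harder-Narasimhan filtrations and twists as in \cite{CP,XZ}, and a form of Kollár's ampleness lemma \cite{Kol90}.

Section~\ref{sec_bounded} proves the boundedness result, and Section~\ref{sec_finite} derives the finite criteria for stability.
Theorem~\ref{thm_main} is proved in Section~\ref{sec_moduli}.
Section~\ref{sec_solitons} contains the proofs of Theorems~\ref{thm_KRS} and~\ref{thm_walls}, and the example.

\section{Destabilizing Fano varieties within a bounded family}\label{sec_bounded}

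\subsection{Description of the stack}
Fix $T$, the Hilbert function $h$ of some $n$-dimensional $T$-Fano variety, and a weight $g$ normalized by $\int g\,\dint\DHm=1$.
The function $h(k)=\sum_\alpha h(k,\alpha)$ is asymptotic to a positive multiple of $k^n$.
The letter $m$ always denotes a large factorial, so that any given integer eventually divides $m$.
Log discrepancies are denoted by $A$.

A \emph{family} is a flat projective morphism $X\to S$ with a fiberwise $T$-action, whose geometric fibers are $T$-Fano, and such that all reflexive powers of $\omega_{X/S}$ are flat and commute with base change.
By Kawamata-Viehweg vanishing, the $R_{k,\alpha}$ are then vector bundles on $S$.
Let $\fF$ be the stack of families with Hilbert function $h$.
Let $\fF_r\subset\fF$ be the open substack where $-rK_X$ is very ample and gives a projectively normal embedding.

Take a $T$-module $V=\bigoplus V_\alpha$ with $\dim V_\alpha=h(r,\alpha)$, and put $G=\prod\GL(V_\alpha)$.
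As in \cite[Chapter~7]{Xu}, we have $\fF_r=[Z_r/G]$, where $Z_r$ classifies families with an equivariant isomorphism $V\simeq R_r$.
The scheme $Z_r$ is of finite type and quasi-affine over a Hilbert scheme, so it has an ample $G$-linearized line bundle.

We use two theorems of Birkar \cite{Bir}.
\begin{itemize}
\item The members of $\fF$ whose log discrepancies are at least a given positive number all lie in one $\fF_r$.
\item For each $r$ there is $c_r>0$ such that $\lct(X;D)\geq c_r$ for all $X\in\fF_r$ and all effective $D\sim_\bbQ-K_X$.
\end{itemize}

\subsection{Test configurations}
By a \emph{test configuration} of $X$ we always mean a special $T$-equivariant one, that is, a morphism $[\bbA^1/\Gm]\to\fF$ sending $1$ to $X$.
Its central fiber $Y$ has an action of $T\times\Gm$, whose Hilbert function we call the \emph{type}.
A non-trivial test configuration comes from a $T$-invariant divisorial valuation $v$, a positive integer multiple of some $\ord_E$.
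Then $R_k(Y)=\gr_vR_k(X)$, and the class of a section $s$ has $\Gm$-weight $v(s)-kA_X(v)$, see \cite[Chapter~4]{Xu}.
This fixes our sign convention.

Let $\nu$ be the Duistermaat-Heckman probability measure of $T\times\Gm$ on $Y$.
Its support is a rational polytope $Q\subset P\times\bbR$, with coordinates $(x,w)$.
Set
\[ \Fut_g=-\int w\,g(x)\,\dint\nu. \]
We call $X$ \emph{$g$-semistable} if $\Fut_g\geq0$ for all test configurations.
We call it \emph{$g$-polystable} if moreover equality forces $Y\simeq X$ as $T$-varieties.
We usually drop $g$ from these words.
Product test configurations show that no variety is semistable unless
\begin{equation}\label{eqn_centered}
\int x\,g(x)\,\dint\DHm=0.
\end{equation}
We assume \eqref{eqn_centered} until Section~\ref{sec_solitons}.
In particular, $0$ is an interior point of $P$.

We attach two more numbers to a test configuration:
\[ a=-\min\nolimits_Q w=A_X(v),\qquad \tau=\max\{w\mid(0,w)\in Q\}. \]
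For rational $\eps\in[0,\frac12]$, put $\Fut^\eps_g=(1-\eps)\Fut_g-\eps\tau$.
We say that $X$ is \emph{$\eps$-semistable} if $\Fut_g^\eps\geq0$ for all test configurations.
The case $\eps>0$ is needed only for projectivity.

\subsection{Basis divisors}
Choose positive rational numbers $g_m(\alpha)$ such that $\sum_\alpha g_m(\alpha)h(m,\alpha)=h(m)$ and $\max_\alpha|g_m(\alpha)-g(\alpha/m)|\to0$.
An \emph{$(m,\eps)$-divisor} on $X$ is a divisor
\[ D=\frac{1-\eps}{m\,h(m)}\sum_i g_m(\alpha_i)\dv(s_i)+\frac{\eps}{m}\dv(s_0)\sim_\bbQ-K_X, \]
where $s_1,\dots,s_{h(m)}$ is a basis of $R_m$ with $s_i\in R_{m,\alpha_i}$, and $0\neq s_0\in R_{m,0}$.
Set
\[ S^\eps_m(v)=\max_Dv(D),\qquad \delta_m^\eps(X)=\inf_D\lct(X;D)=\inf_E\frac{A_X(E)}{S_m^\eps(\ord_E)}. \]
For $T$-invariant $v$, the maximum is attained whenever the classes of the $s_i$ form a basis of $\gr_vR_m$ and, if $\eps>0$, the value $v(s_0)$ is maximal.

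For a test configuration, put $\Fut_{g,m}=-\frac1{mh(m)}\sum g_m(\alpha_i)w_i$, where $(\alpha_i,w_i)$ are the weights of $R_m(Y)$.
Let $m\tau_m$ be the largest weight on $R_{m,0}(Y)$.
Then
\begin{equation}\label{eqn_AS}
A_X(v)-S_m^\eps(v)=(1-\eps)\Fut_{g,m}-\eps\tau_m .
\end{equation}
Here $\Fut_{g,m}\to\Fut_g$, and $\tau_m\leq\tau$ with equality for large $m$.

\begin{lem}\label{lem_flags}
Suppose $r$ divides $m$.
Then $\delta_m^\eps$ is lower semicontinuous on $\fF_r$.
If $X\in\fF_r$ and $T'\supset T$ is a torus in $\Aut(X)$, the two infima defining $\delta^\eps_m(X)$ are attained, by a $T'$-invariant $E$ and by a divisor $D$ built from $T'$-eigenvectors.
\end{lem}

\begin{proof}
Choose a complete flag in each $R_{m,\alpha}$ and a line in $R_{m,0}$.
Let $\mathfrak a$ be the formal product of the base ideals of all these subspaces, with the coefficients of $D$ as exponents.
Then $S^\eps_m(v)$ is the maximum of $v(\mathfrak a)$ over all choices, so $\delta^\eps_m$ is the minimum of $\lct(\mathfrak a)$.
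The choices form a projective variety, and $\lct$ is constructible and lower semicontinuous in families.
This gives the first claim.

The set of minimizers is closed, so it contains a $T'$-fixed point.
An equivariant log resolution of the corresponding ideals provides $E$.
Eigenvectors compatible with $\ord_E$ then provide $D$.
\end{proof}

Fix a positive rational number $\kappa\leq\frac{\min g}{4(n+1)}$.

\begin{lem}\label{lem_compatible}
Fix $\ell\geq1$.
For large $m$, the following holds for all $X\in\fF$ and all $\eps$.
Given a $T$-eigenvector $s\in R_\ell$ and a $T$-invariant valuation $v$, there is an $(m,\eps)$-divisor $D\geq\frac\kappa\ell\dv(s)$ with $v(D)=S^\eps_m(v)$.
\end{lem}

\begin{proof}
The ring $\gr_vR$ is a domain.
Choose a homogeneous basis of $\gr_vR_m$ compatible with divisibility by powers of the class of $s$.
Lift it to eigenvectors divisible by the same powers of $s$.
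The total power of $s$ is $\sum_{j\geq1}h(m-j\ell)$, which is asymptotic to $\frac{m\,h(m)}{(n+1)\ell}$.
Finally take $s_0$ with $v(s_0)$ maximal.
\end{proof}

\subsection{The degeneration associated to a valuation}
Let $O$ be either $\bbC$ or a discrete valuation ring essentially of finite type over $\bbC$.
Let $X$ be a family over $O$, and let $X_0$ be its closed fiber, viewed as a divisor ($X_0=0$ if $O=\bbC$).
Let $v=b\ord_E$ be $T$-invariant, with $b$ a positive integer, and put $A=A_{X,X_0}(v)$.
For $s\in R_k$, the number $w(s)=v(s)-kA$ is an integer.
Set
\[ \cR=\bigoplus_{k\geq0}\cR_k,\qquad \cR_k=\bigoplus_{p\in\bbZ}t^{-p}\{s\in R_k\mid w(s)\geq p\},\qquad \cX=\Proj\cR . \]
The complement of $Y=\{t=0\}$ in $\cX$ is $X\times\Gm$.
For a divisor $\Gamma$ on $X$, we write $\overline\Gamma$ for the closure of $\Gamma\times\Gm$.

\begin{lem}\label{lem_rees}
Let $\Gamma\sim_\bbQ-K_X$ be effective, with $(X,X_0+\Gamma)$ log canonical and $\eta:=A-v(\Gamma)<1$.
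Then $\cR$ is finitely generated, $\cX$ is klt, $Y$ is a prime Cartier divisor, and $-K_\cX$ is ample over $\cR_0$.
Moreover $(\cX,\overline{X_0}+\overline\Gamma+(1-\eta)Y)$ is log canonical.
\end{lem}

\begin{proof}
For $\theta<1$ close to $1$, the pair $(X,\theta(X_0+\Gamma))$ is klt and log Fano over $O$, and $E$ has log discrepancy less than $1$.
By \cite[Corollaries~1.4.3 and~1.3.2]{BCHM}, $E$ can be extracted on a model of Fano type, and $\cR$ is finitely generated.
The ring $\cR$ is normal, since it is cut out of $R[t^{\pm1}]$ by a valuation, and $\cR/t\cR$ is a domain.
So $Y$ is prime, and $\ord_Y$ is the Gauss extension of $v$ giving $t$ the value $1$.
For divisible $k$, the classes of $\mathcal O(k)$ and $-kK_\cX$ agree away from the principal prime divisor $Y$, hence everywhere.

Choose a rational $k$-canonical form $\omega$ on $X$ with divisor $-k(X_0+\Gamma)$, and put $\Omega=\omega\otimes(\dint t/t)^k$.
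On $X\times\bbA^1$, the boundary $-\frac1k\dv\Omega$ is log canonical, and $\ord_Y$ has log discrepancy $A_{X,X_0+\Gamma}(v)=\eta$ with respect to it.
So on $\cX$ we have $-\frac1k\dv\Omega=\overline{X_0}+\overline\Gamma+(1-\eta)Y$.
Both pairs have log discrepancies $1+\frac1k\ord(\Omega)$.
Every divisor over $\cX$ has a center on $X\times\bbA^1$, which is proper over $O[t]$.
Hence the pair on $\cX$ is log canonical.
Since $\eta<1$ and $\cX\setminus Y$ is klt, $\cX$ is klt.
\end{proof}

The reflexive powers of $\omega_\cX$ are then Cohen-Macaulay \cite[Corollary~5.25]{KM}.
So if $\cR_0$ is regular and $\cX$ is flat over it with klt fibers, then $\cX$ is a family in our sense.

\subsection{Boundedness of the degenerations}
One large linear system with mild singularities is enough to bound all log discrepancies from below.

\begin{lem}\label{lem_count}
Let $(Y,\Delta)$ be a normal projective pair of dimension $n$, let $D\geq0$ be $\bbQ$-Cartier, and let $\gamma>0$.
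Let $W\subset\bbC(Y)$ be a vector space containing $1$.
Assume that for all $0\neq f\in W$, the divisor $D_f=D+\dv(f)$ is effective and $(Y,\Delta+\gamma D_f)$ is log canonical.
If $\dim W>(1+2(n-1)/\gamma)^{n-1}$, then all log discrepancies of $(Y,\Delta)$ exceed $\gamma/2$.
\end{lem}

\begin{proof}
Suppose a prime divisor $F$ on a resolution has $A_{Y,\Delta}(F)\leq\gamma/2$.
The numbers $\ord_F(D_f)$ lie in $[0,\frac12]$ and differ by integers.
So $\ord_F(f)=0$ for all $0\neq f\in W$.
At a general point $y\in F$, all $f\in W$ are therefore regular.

Let $j=\lfloor2(n-1)/\gamma\rfloor+1$.
Let $v$ be the monomial valuation at $y$ with weight $j$ on an equation of $F$ and weight $1$ on the other coordinates.
If $f\neq0$ and $f|_F$ vanishes to order at least $j$ at $y$, then $v(D_f)\geq v(f)\geq j$, whence
\[ \gamma j\leq A_{Y,\Delta}(v)=jA_{Y,\Delta}(F)+n-1\leq\gamma j/2+n-1. \]
This contradicts the choice of $j$.
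So $W$ injects into $\mathcal O_{F,y}/\mathfrak m_y^j$.
That space has dimension at most $j^{n-1}$, against the assumption on $\dim W$.
\end{proof}

\begin{prop}\label{prop_key}
Let $c>0$.
There is an integer $r$, depending only on $h$, $c$ and $\kappa$, such that the following holds for all large $m$, all $\eps$, and all $X\in\fF$ with $\delta:=\delta_m^\eps(X)\geq c$.
\begin{enumerate}
\item The variety $X$ lies in $\fF_r$.
\item If $\delta<1$, every $T$-invariant divisor $E$ computing $\delta$ defines a test configuration, and its central fiber $Y$ lies in $\fF_r$.
\item If in addition $\eps=0$, then $\delta^0_m(Y)\geq\delta$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose $\ell$ such that $h(\ell)>(1+2(n-1)/\gamma)^{n-1}$, where $\gamma=c\kappa/\ell$.
This is possible because the two sides grow like $\ell^n$ and $\ell^{n-1}$.
Choose $r$ such that $\fF_r$ contains all members of $\fF$ with log discrepancies at least $\gamma/2$.
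Take $m$ divisible by $r$ and large enough for Lemma~\ref{lem_compatible}.

(1) By that lemma, $(X,\gamma\dv s)$ is log canonical for every eigenvector $s\in R_\ell$.
The same then holds for every $0\neq s\in R_\ell$, because $\dv s$ specializes under $T$ to the divisor of an eigenvector.
Now apply Lemma~\ref{lem_count}.

(2) Put $v=\ord_E$, and let $D$ be any $(m,\eps)$-divisor with $v(D)=S_m^\eps(v)$.
For a general effective $H\sim_\bbQ-K_X$, Lemma~\ref{lem_rees} applies to $\Gamma=\delta D+(1-\delta)H$, with $\eta=0$.
Hence
\begin{equation}\label{eqn_lc}
(\cX,Y+\delta\overline D)\text{ is log canonical.}
\end{equation}
Let $Y'$ be the normalization of $Y$, and $\Delta'$ the different on $Y'$.
The space $\cR_\ell/t\cR_\ell=\gr_vR_\ell$ has dimension $h(\ell)$, and defines a linear system of effective $\bbQ$-Cartier divisors $D'$ on $Y'$.
By Lemma~\ref{lem_compatible}, \eqref{eqn_lc} and adjunction, $(Y',\Delta'+\gamma D')$ is log canonical when $D'$ comes from an eigenvector of $T\times\Gm$.
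As in (1), this extends to every $D'$.

By Lemma~\ref{lem_count}, the log discrepancies of $(Y',\Delta')$ exceed $\gamma/2$.
By inversion of adjunction, $(\cX,Y)$ is plt.
So $Y$ is normal, and $\Delta'=0$ because $Y$ is Cartier.
Thus $\cX$ is a test configuration and $Y\in\fF_r$.

(3) By Lemma~\ref{lem_flags}, $\delta^0_m(Y)$ is computed by a $T\times\Gm$-eigenbasis of $R_m(Y)=\gr_vR_m$.
Lifting this basis gives a divisor $D$ with $v(D)=S^0_m(v)$.
We conclude by \eqref{eqn_lc} and adjunction.
\end{proof}

\section{Finite criteria for stability}\label{sec_finite}

\subsection{Combinatorial data associated to a bounded family}

\begin{lem}\label{lem_list}
For each $r$ there are finitely many subsets $C_i\subset\fF_r(\bbC)$ and non-trivial types $h_i$, independent of the weight, with the following properties.
\begin{enumerate}
\item Every $X\in C_i$ has a test configuration of type $h_i$.
\item Consider a test configuration of $X$ with central fiber in $\fF_r$.
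There are numbers $u_i\geq0$, with $u_i=0$ unless $X\in C_i$, such that each of its invariants $\Phi\in\{\Fut_g,\Fut_{g,m},a,\tau\}$ equals $\sum u_i\Phi(h_i)$.
\end{enumerate}
\end{lem}

\begin{proof}
Embed $Z=Z_r$ equivariantly in the projective space of a $G$-module, and fix a maximal torus $S\subset G$.
A test configuration with central fiber in $\fF_r$ is given by a point $z\in Z$ and a cocharacter $\rho$ of $S$ with $\lim_{t\to0}\rho(t)z\in Z$.
Take a complete rational fan in the cocharacter space such that every difference of two weights of the module has constant sign on the relative interior of each cone $\sigma$.
For $\rho$ in that relative interior, the limit $z_\sigma\in\overline Z$ depends only on $z$ and $\sigma$.
It is fixed by the subtorus $S_\sigma$ spanned by $\sigma$.

Suppose $z_\sigma\in Z$, and let $\rho$ be any cocharacter in the closed cone $\sigma$.
The limit $z_\rho$ of $z$ under $\rho$ has $z_\sigma$ in the closure of its $S$-orbit.
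As $\overline Z\setminus Z$ is closed and invariant, $z_\rho$ lies in $Z$.
The points $z_\rho$ and $z_\sigma$ lie in the same connected component of $Z^\rho$.
So the type of $(z,\rho)$ can be read from the action of $T\times S_\sigma$ on the variety $X_{z_\sigma}$.

The Hilbert function of this action depends only on the component of $Z^{S_\sigma}$ containing $z_\sigma$.
Fix one of the finitely many pairs formed by a cone and such a component.
Then $\Fut_g$ and $\Fut_{g,m}$ are linear in $\rho\in\sigma$, while $a$ and $\tau$ are support functions of rational polytopes.
Subdivide $\sigma$ into rational cones on which $a$ and $\tau$ are linear.
Each ray generator gives a type $h_i$, and we let $C_i$ consist of the $X_z$ with $z_\sigma$ in the chosen component.
Trivial types contribute zero and are discarded.
\end{proof}

Since all $a(h_i)$ are positive, there is a sequence $\eta_m\to0$ such that
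\begin{equation}\label{eqn_uniform}
|\Fut_{g,m}-\Fut_g|\leq\eta_m\,a
\end{equation}
for all test configurations with central fiber in $\fF_r$.

\subsection{Semistability criterion}

\begin{prop}\label{prop_criterion}
Each $r$ has a multiple $r'$, depending only on $h$, $r$ and $\kappa$, such that the following holds for every $\eps$.
\begin{enumerate}
\item Suppose $X\in\fF_r$ is not $\eps$-semistable, and let $T'\supset T$ be a torus in $\Aut(X)$.
Then some $T'$-equivariant test configuration with central fiber in $\fF_{r'}$ has $\Fut^\eps_g<0$.
\item Let $\eta>0$ be small, and then let $m$ be large.
A variety $X\in\fF_r$ is $\eps$-semistable if and only if $\delta_m^\eps(X)\geq1-\eta$.
If it is not, the test configurations of Proposition~\ref{prop_key} have $\Fut^\eps_g<0$.
\end{enumerate}
\end{prop}

\begin{proof}
We have $\delta^\eps_m\geq c_r$ on $\fF_r$.
Let $r'$ be a multiple of $r$ given by Proposition~\ref{prop_key} for $c=c_r$, and use \eqref{eqn_uniform} for $\fF_{r'}$.
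If $\delta=\delta^\eps_m(X)<1-\eta$, then by \eqref{eqn_AS} the test configurations of Proposition~\ref{prop_key} satisfy
\begin{equation}\label{eqn_negative}
\Fut^\eps_g\leq(1-\delta^{-1}+\eta_m)\,a\leq(\eta_m-\eta)\,a .
\end{equation}
This is negative for large $m$, uniformly in $X$.

Conversely, suppose $X$ has a test configuration with $\Fut_g^\eps<0$.
By \eqref{eqn_AS}, $\delta^\eps_m(X)<1-\eta$ for small $\eta$ and large $m$, with bounds depending only on the type.
Choosing $E$ invariant under $T'$ by Lemma~\ref{lem_flags}, we get (1) from \eqref{eqn_negative}.
By (1) and Lemma~\ref{lem_list}, the destabilizing type can be taken from a finite list.
So the bounds are uniform in $X$, which proves (2).
\end{proof}

\begin{cor}\label{cor_stack}
\begin{enumerate}
\item The $\eps$-semistable varieties form an open substack of $\fF$ of finite type.
For $\eps=0$ we denote it by $\fM=\fM_g$.
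\item A test configuration of a semistable variety has a semistable central fiber if and only if $\Fut_g=0$.
\item Let $T'\supset T$ be a torus in $\Aut(X)$, and regard $X$ as a $T'$-Fano variety with the pulled back weight.
This does not affect semistability.
If $X$ is polystable for $T$ and $T'$ is maximal, then $X$ is $\eps$-semistable for $T'$, for some $\eps>0$.
\end{enumerate}
\end{cor}

\begin{proof}
(1) Openness follows from Proposition~\ref{prop_criterion}(2) and Lemma~\ref{lem_flags}.
Each $\eps$-semistable variety has $\delta^\eps_m\geq\frac12$ for large $m$, so Proposition~\ref{prop_key}(1) gives boundedness.

(2) We argue as in \cite{LWX}.
Let $\rho$ be the $\Gm$-action on the central fiber $Y$.
If $Y$ is semistable, its product test configurations for $\rho^{\pm1}$ show that $\Fut_g=0$.
Now suppose that $\Fut_g=0$ and $Y$ is not semistable.
Then $Y$ has a destabilizing test configuration equivariant under $T$ and $\rho$.
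In a suitable $Z_r$, the two degenerations are given by commuting cocharacters $\rho$ and $\rho'$.
For large $N$, the cocharacter $N\rho+\rho'$ degenerates $X$ to the central fiber of $\rho'$.
Its invariant is $\Fut_g(\rho')<0$, a contradiction.

(3) The first claim follows from Proposition~\ref{prop_criterion}(1).
For the second, apply that proposition and Lemma~\ref{lem_list} to the torus $T'$.
It is enough to have $\Fut_g^\eps(h_i)\geq0$ for the finitely many $i$ with $X\in C_i$.
If $\Fut_g(h_i)>0$, this holds for small $\eps$.
If $\Fut_g(h_i)=0$, the central fiber is isomorphic to $X$, so $T'$ is a maximal torus of its automorphism group.
Then $\Gm$ acts through $T'$, so $w$ is a linear function of $x$ on $Q$, and $\tau(h_i)=0$.
\end{proof}

\section{The moduli space}\label{sec_moduli}

\subsection{Existence of a good moduli space}

\begin{prop}\label{prop_gms}
The stack $\fM$ has a separated good moduli space $M$, whose complex points are the polystable varieties.
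\end{prop}

\begin{proof}
The stack $\fM$ is of finite type with affine diagonal.
By \cite[Theorem~A]{AHLH}, it has a separated good moduli space if it is $\Theta$-reductive and S-complete.
As in \cite{ABHX}, it is enough to test these conditions on discrete valuation rings $O$ essentially of finite type over $\bbC$.
Let $\pi$ be a uniformizer, $K$ the fraction field, and $X\in\fM(O)$.
We treat the two conditions together.
\begin{itemize}
\item[($\Theta$)] We are given a test configuration of $X_K$ with semistable central fiber, which we may assume non-trivial.
Let $v$ be its valuation, and put $u=\pi$.
\item[(S)] We are given $X'\in\fM(O)$ with $X'_K=X_K$.
Let $v=\ord_{X'_0}$, and put $u=\pi/t$.
Here $w(s)\geq p$ means that $s\in\pi^pR_k(X')$.
\end{itemize}
Form $\cR$ and $\cX$ as in Lemma~\ref{lem_rees}.
In both cases $\cR_0=O[u,t]$ is regular, with parameters $u,t$ at the origin.
Each $R_k$ has a $T$-eigenbasis $(s_i)$ such that the $t^{-w(s_i)}s_i$ form an $\cR_0$-basis of $\cR_k$.
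To find one, split the saturated filtration in case ($\Theta$), and diagonalize the two lattices in case (S).
We call such bases \emph{adapted}.
Away from the origin of $\Spec\cR_0$, the scheme $\cX$ is the family that we have to extend.
So it suffices to show that $\cX$ is a family whose fiber $X_{00}=\{u=t=0\}$ is semistable.

\emph{Finite generation.}
Let $D$ be the $(m,0)$-divisor of an adapted basis of $R_m$.
The number
\[ \sigma_m=v(D)-A=\frac1{m\,h(m)}\sum_i g_m(\alpha_i)w(s_i) \]
does not depend on the adapted basis.
By Proposition~\ref{prop_criterion}(2) and Lemma~\ref{lem_flags}, there are rational numbers $\theta_m<1$ tending to $1$ such that $\delta_m^0>\theta_m$ at all geometric points of $\fM$.
By inversion of adjunction, $(X,X_0+\theta_mD)$ is log canonical.
Hence $\limsup\sigma_m\leq0$.

In case (S), exchanging $X$ and $X'$ changes the sign of $\sigma_m$, so $\sigma_m\to0$.
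In case ($\Theta$), we have $\sigma_m\to-\Fut_g=0$ by Corollary~\ref{cor_stack}(2).
That corollary applies over finitely generated extensions of $\bbC$, by spreading out and openness.
Now take $\Gamma=\theta_mD+(1-\theta_m)H$ with $H\sim_\bbQ-K_X$ general.
Lemma~\ref{lem_rees} applies, with $\eta\to0$ as $m\to\infty$.
So $\cX$ is klt, and it is projective and flat over $\cR_0$.

\emph{Singularities of $X_{00}$.}
Write $\bar\cR=\cR/(u,t)$.
Let $\bar s\in\bar\cR_\ell$, with $\ell\geq1$, be an eigenvector of $T\times\Gm$ which is not nilpotent.
Lift it to $t^{-w(s)}s$.
Choose a homogeneous basis of $\bar\cR_m$ compatible with the subspaces $\bar s^j\bar\cR_{m-j\ell}$, and lift it preserving divisibility.
By the graded Nakayama lemma we get an adapted basis.

The fiber $X_{00}$ has pure dimension $n$, and $\bar s$ is non-zero on one of its components.
So $\dim\bar s^j\bar\cR_{m-j\ell}$ is at least a fixed positive multiple of $(m-j\ell)^n$.
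Therefore $D\geq\gamma\dv(s)$ for some $\gamma>0$ independent of $m$.
Letting $m\to\infty$ in Lemma~\ref{lem_rees}, we find that
\begin{equation}\label{eqn_two}
\bigl(\cX,\ \dv(u)+\dv(t)+\gamma\,\overline{\dv(s)}\bigr)\text{ is log canonical.}
\end{equation}

In particular $(\cX,\dv(ut))$ is log canonical.
At a generic point of $X_{00}$, the divisor $\dv(ut)$ thus has a node \cite[Theorem~2.31]{Kol13}.
So $X_{00}$ is generically reduced, and each of its components is a log canonical center.
As $X_{00}$ is Cohen-Macaulay, it is reduced.

A log canonical center strictly contained in $X_{00}$ would be invariant under $T\times\Gm$.
Some $\bar s$ as above would vanish on it, contradicting \eqref{eqn_two}.
Hence $X_{00}$ is irreducible and is a minimal center, so it is normal.
Then $Y$ is normal near $X_{00}$.
Applying adjunction twice to \eqref{eqn_two}, we see that for each $\bar s$ the pair $(X_{00},\gamma\dv\bar s)$ is log canonical for some $\gamma>0$.
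By the same argument $X_{00}$ has no log canonical center, so it is klt.
It is geometrically connected by Zariski's connectedness theorem.
Thus $\cX$ is a family.

\emph{Semistability.}
The restriction of $\cX$ to $\{u=0\}$ is a test configuration of $X_0$ with $\Fut_g=-\lim\sigma_m=0$.
So $X_{00}$ is semistable by Corollary~\ref{cor_stack}(2), and $M$ exists.

The complex points of $M$ are the closed points of $\fM$.
Every complex point of $\fM$ degenerates to a closed one through a test configuration \cite{AHLH}.
By Corollary~\ref{cor_stack}(2) again, the closed points are the polystable ones.
\end{proof}

\subsection{The weighted CM class}
Let $X\to C$ be a family in $\fF_r$ over a smooth projective curve.
Put $L=-K_{X/C}$, let $F$ be the class of a fiber, and choose an integer $e$ with $L+eF$ ample.
Define
\[ \lambda_m=-\frac1{m\,h(m)}\sum_\alpha g_m(\alpha)\det R_{m,\alpha},\qquad \lambda(X/C)=\lim_m\deg_C\lambda_m . \]
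For large $m$, Riemann-Roch gives
\[ \dim H^0(X,m(L+eF))_\alpha=\deg R_{m,\alpha}+(me+\chi(\mathcal O_C))\,h(m,\alpha). \]
So the limit exists, because the Duistermaat-Heckman measure of $(X,L+eF)$ does.

\begin{lem}\label{lem_CM}
There is an $\bbR$-line bundle $\lambda_g$ on $\fF_r$ of degree $\lambda(X/C)$ on every such curve.
Its weight at the central fiber of a test configuration is $\Fut_g$.
If $\fM\subset\fF_r$, then $\lambda_g$ descends to $M$.
\end{lem}

\begin{proof}
For $k\geq h(r)$, the Koszul complex with terms $\bigwedge^jR_r\otimes R_{(k-j)r}$ is exact, by the vanishing of higher cohomology.
Take its weight spaces and argue by induction on $k$.
This shows that all the $\det R_{kr,\alpha}$ lie in a finitely generated subgroup $\Pi$ of the Picard group of $\fF_r$.
So $\lambda_m$ converges in the quotient of $\Pi\otimes\bbR$ by the classes of degree zero on all curves.
Let $\lambda_g\in\Pi\otimes\bbR$ lift the limit.
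The weight of a line bundle at a $\Gm$-action is its degree on the associated isotrivial family over $\bbP^1$.
Hence the weight of $\lambda_g$ is $\lim\Fut_{g,m}=\Fut_g$.

On $\fM$ all these weights vanish.
Since weights are integral linear forms on $\Pi$, the class $\lambda_g$ is a real combination of line bundles with the same property.
Stabilizers of closed points of $\fM$ are reductive, with a bounded number of components.
So they act trivially on a fixed power of these line bundles, and those powers descend by \cite[Theorem~10.3]{Alp}.
\end{proof}

We call $\lambda_g$ the \emph{weighted CM class}.
To estimate it we use the following semipositivity theorem \cite[Section~6]{CP}.
Let $f:X\to C$ be the projection, and let $\Gamma\geq0$ be klt on a general fiber.
If $N$ is a Cartier divisor with $N-K_{X/C}-\Gamma$ ample, then $f_*\mathcal O(N)$ is nef.

Write $\mu_{\min}$ and $\mu_{\max}$ for the extreme Harder-Narasimhan slopes.
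Let $j\in\{0,r\}$, and suppose that $\Gamma\equiv kL+bF$ is effective and klt on some fiber, with rational $b$ and $k<j+1$.
Then
\begin{equation}\label{eqn_semipos}
\mu_{\min}(R_j)\geq-b-(j+1-k)e .
\end{equation}
Indeed, after a finite base change the right hand side is an integer $-d$, and we take $N=jL+dF$.

We also recall how sections extend.
A vector in a fiber of a subbundle $W\subset R_m$ with $\mu_{\min}(W)\geq\mu$ extends to a global section after a twist of degree $-\mu+O(1)$, where $O(1)$ depends only on the genus.
So its divisor extends to an effective divisor on $X$ of class $mL+(-\mu+O(1))F$.

Tensor products of semistable bundles are semistable, so $\mu_{\max}(R_{k,\alpha})$ is superadditive in $(k,\alpha)$.
It is at most linear in $k$, since $L+bF$ is not pseudoeffective for $b\ll0$.
Set
\[ \mu_0=\sup_{r\mid k}\frac{\mu_{\max}(R_{k,0})}{k}=\lim_m\frac{\mu_{\max}(R_{m,0})}{m}. \]

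\begin{lem}\label{lem_nonneg}
If some fiber is $\eps$-semistable, then $(1-\eps)\lambda(X/C)\geq\eps\mu_0$.
In particular, $\lambda(X/C)\geq0$ if some fiber is semistable.
\end{lem}

\begin{proof}
On that fiber, choose bases compatible with the Harder-Narasimhan filtrations of the $R_{m,\alpha}$.
Choose $s_0$ in the part of $R_{m,0}$ of maximal slope.
The resulting $(m,\eps)$-divisor extends to an effective $D\equiv L+b_mF$, with $b_m\to(1-\eps)\lambda(X/C)-\eps\mu_0$.
Fix a rational $k\in(0,1)$.
For large $m$, the divisor $kD$ is klt on the fiber by Proposition~\ref{prop_criterion}(2).
So \eqref{eqn_semipos} with $j=0$ gives $kb_m+(1-k)e\geq0$.
Let $m\to\infty$, and then $k\to1$.
\end{proof}

\subsection{Properness}

\begin{prop}\label{prop_proper}
After a finite base change, any family in $\fM$ over a smooth curve $C^\circ$ extends to a family in $\fM$ over the smooth compactification $C$.
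Hence $M$ is proper.
\end{prop}

\begin{proof}
By \cite[Theorem~1]{LX}, after a finite base change the family extends to a family $X\to C$ of klt Fano varieties.
That construction starts from a semistable reduction, which we take $T$-equivariant.
It continues by operations of the minimal model program, which preserve the action of a connected group.
So $X\to C$ is a family in $\fF$.

Choose $c>0$ such that all fibers have $\delta_m^0\geq c$ for all $m$.
Take $r$ from Proposition~\ref{prop_key}.
Then fix $m$ large enough for that proposition and for Proposition~\ref{prop_criterion}(2).
The condition $\delta^0_m\geq c$ defines an open substack $[U/G]\subset\fF_r$ which contains our family.
By these two propositions, \emph{every unstable member of $[U/G]$ has a test configuration with $\Fut_g<0$ and central fiber in $[U/G]$}.
On $U$, write $\lambda_g=\sum b_iL_i$ with $b_i\in\bbR$ and $L_i$ very ample and $G$-linearized.

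Fix $p\in C\setminus C^\circ$.
Let $K$ be an algebraic closure of $\bbC(C)$.
Extend $\ord_p$ to a valuation $\val:K^*\to\bbQ$, with valuation ring $O$.
Our family gives a point $z\in U(O)$.
Call $\gamma\in G(K)$ a \emph{model} if $\gamma z\in U(O)$.
The linearization then sends a generator of $z^*L_i$ to $u_i$ times a generator of $(\gamma z)^*L_i$, for some $u_i\in K^*$.
Define $\hgt(\gamma)=\sum b_i\val(u_i)$.

\emph{The height is bounded below.}
A model is defined over a finite Galois cover $C'\to C$.
Use it and its conjugates to reglue the pulled back family at the points above $p$.
The new family $X'$ has
\[ \lambda(X'/C')=\deg(C'/C)\bigl(\lambda(X/C)+\hgt(\gamma)\bigr), \]
and this is non-negative by Lemma~\ref{lem_nonneg}.

\emph{The infimum is attained.}
Cover $U$ by finitely many affine open sets $U'$ on which the $L_i$ are trivial.
Each point of $U(O)$ lies in some $U'(O)$.
On the $K$-variety $\{\gamma\mid\gamma z\in U'\}$, the $u_i$ can be taken to be invertible regular functions.
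The condition $\gamma z\in U'(O)$ reads $\val f_l(\gamma z)\geq0$, for finitely many generators $f_l$ of $\bbC[U']$.

Stratify this variety according to which $f_l$ vanish.
On each stratum, the $u_i$ and the remaining $f_l$ define a map to a torus, with constructible image.
The valuations of the $K$-points of a constructible subset of a torus are exactly the rational points of a finite union of closed rational polyhedra \cite[Theorems~3.2.3 and~3.3.5]{MS}.
So the set of heights is the set of values of a linear function at the rational points of finitely many closed rational polyhedra.
Being bounded below, this function attains its minimum on a face, hence at a rational point.

\emph{A minimizer is semistable.}
Replace $z$ by $\gamma z$ for a model $\gamma$ of minimal height, so that all heights become non-negative.
Suppose the reduction $z_0\in U(\bbC)$ of $z$ is unstable.
Choose a cocharacter $\rho$ of $G$ with $z_1=\lim_{t\to0}\rho(t)z_0\in U$ and $\Fut_g(\rho)<0$.
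In the embedding given by $L_i$, a primitive lift of $z$ differs from a lift of $z_0$ by a vector of positive valuation.
So if $t\in K$ has small positive valuation, the lifts of $\rho(t)z$ and $\rho(t)z_0$ have the same leading term.

Thus $\rho(t)z$ reduces to $z_1$, and $\rho(t)$ is a model.
Moreover $\val(u_i)$ is $\val(t)$ times the weight of $L_i$ at $(z_1,\rho)$.
The sign is that of our convention, since a section of weight $w$ in $R_r$ is replaced by $t^{-w}$ times itself.
By Lemma~\ref{lem_CM}, $\hgt(\rho(t))=\val(t)\Fut_g(\rho)<0$, a contradiction.

We do this at each point of $C\setminus C^\circ$ and pass to a common Galois cover.
This proves the first claim.
Any curve in $M$ lifts generically to $\fM$ after a finite cover, so the separated space $M$ is proper.
\end{proof}

\subsection{Projectivity}
Given a cocharacter $\xi$ of $T$, we can reglue a family $X\to C$ by $\xi$ near a point $q\in C$.
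This \emph{twist} replaces $R_{k,\alpha}$ by $R_{k,\alpha}(-\langle\xi,\alpha\rangle q)$.
It changes neither the fibers nor, by \eqref{eqn_centered}, the number $\lambda(X/C)$.

\begin{lem}\label{lem_slopes}
Fix $r$ and $\eps>0$.
There is a constant $\beta$ with the following property.
Let $X\to C$ be a family in $\fF_r$ with a fiber that is semistable and $\eps$-semistable, and let $\Lambda>\lambda(X/C)$ be rational.
After a finite base change, which multiplies $\Lambda$ by its degree, and a twist, we have
\[ \mu_{\max}(R_k)\leq k\Lambda/\eps\quad\text{whenever } r\mid k,\qquad \mu_{\min}(R_r)\geq-(r+1)\beta\Lambda . \]
\end{lem}

\begin{proof}
By Lemma~\ref{lem_nonneg}, $\Lambda>0$ and $\mu_0<\Lambda/\eps$.
Consider the convex hull of the points $\frac1k(\alpha,\mu_{\max}(R_{k,\alpha}))$ with $r\mid k$.
By superadditivity, it meets the vertical axis at heights at most $\mu_0$.
Since $0$ is interior to $P$, the concave upper envelope of this hull has a supergradient at $0$.
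Perturbing it, we get a rational $\xi$ with
\[ \mu_{\max}(R_{k,\alpha})\leq k\Lambda/\eps+\langle\xi,\alpha\rangle . \]
A base change makes $\xi$ integral, and the twist by $\xi$ gives the first inequality.

Fix a rational $\theta\in(0,1)$ with $(r+1)\theta<c_r$.
Fix an integer $\beta$ with $4/(\eps\beta\min g)<\theta^n$.
List the slopes $\mu_i$ of the bundles $R_{m,\alpha}$ with multiplicity, and let $\alpha_i$ be their weights.
For large $m$,
\[ \frac1{h(m)}\sum_i g_m(\alpha_i)\Bigl(\frac\Lambda\eps-\frac{\mu_i}m\Bigr)=\frac\Lambda\eps+\deg\lambda_m\leq\frac{2\Lambda}\eps, \]
and all terms of the sum are non-negative.
Let $W\subset R_m$ be the part of slope at least $-m\beta\Lambda$.
Its corank is then at most $4h(m)/(\eps\beta\min g)$, which is less than $h(\theta m)$ for large $m$.

Let $v$ be a divisorial valuation on a fiber.
Choose a section $s$ of degree $(1-\theta)m$ on that fiber with $v(s)=0$.
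By the corank bound, $sR_{\theta m}$ meets $W$ non-trivially.
So the base ideal $\mathfrak b$ of $W$ on the fiber has $v(\mathfrak b)\leq\theta mA(v)/c_r$.
Hence $\lct(\mathfrak b)>(r+1)/m$.

Fix a rational $k\in(0,r+1)$.
Extending and averaging general members of $W$, we get an effective $\Gamma\equiv k\bigl(L+(\beta\Lambda+O(1/m))F\bigr)$ which is klt on the fiber.
Apply \eqref{eqn_semipos} with $j=r$, then let $m\to\infty$ and $k\to r+1$.
\end{proof}

\begin{lem}\label{lem_degree}
Let $W\subset Z_r$ be an irreducible, locally closed, $G$-invariant subvariety.
Assume its points are semistable and $\eps$-semistable for a fixed $\eps>0$.
Let $\varphi$ be a $G$-invariant rational function on $W$.
There are a constant $\beta'$ and an invariant dense open set $W^\circ\subset W$ such that
\[ \deg(\varphi:C\to\bbP^1)\leq\beta'\lambda(X/C) \]
for every family $X\to C$ in $\fF_r$ whose general fiber lies in $[W^\circ/G]$.
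\end{lem}

\begin{proof}
Fix $k$ so large that the quotient $\Sym^kV\to R_{kr}$ determines a point of $Z_r$ up to the scalars of $G$.
Then $\varphi=p/q$, where $p$ and $q$ are forms of some degree $d$ in the Plücker coordinates of this quotient.
Let $W^\circ$ be the set of points where $\varphi$ is regular and on whose orbit $q$ is not identically zero.

On $C$, put $H=\Hom_T(V,R_r)$, so that $\mu_{\min}(H)=\mu_{\min}(R_r)$.
An element of $H$ induces a map $\Sym^kV\to R_{kr}$, and we evaluate $p$ and $q$ on its maximal minors.
By polarization we get morphisms
\[ \tilde p,\tilde q:H^{\otimes N}\to(\det R_{kr})^{\otimes d},\qquad N=dk\,h(kr). \]
Looking at invertible elements over a general point, we see that $\tilde q\neq0$ and $\tilde p=\varphi\tilde q$.
So $\tilde q$ vanishes on the polar divisor of $\varphi$.
Its image is a quotient of $H^{\otimes N}$, whence
\[ N\mu_{\min}(R_r)\leq d\deg R_{kr}-\deg\varphi . \]
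Apply this after the base change and twist of Lemma~\ref{lem_slopes}, which do not change the ratio $\deg\varphi/\Lambda$.
We get $\deg\varphi\leq N\bigl(r/\eps+(r+1)\beta\bigr)\Lambda$.
Let $\Lambda\to\lambda(X/C)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_main}]
By Corollary~\ref{cor_stack} and Propositions~\ref{prop_gms} and~\ref{prop_proper}, only the ampleness of $\lambda_g$ remains.
Every complete curve in $M$ lifts to $\fM$ after a finite cover, so $\lambda_g$ is nef by Lemma~\ref{lem_nonneg}.
We use the Nakai-Moishezon criterion for $\bbR$-line bundles on proper algebraic spaces \cite{FM}.
It asks us to show that $\lambda_g^d\cdot N>0$ for every integral closed subspace $N\subset M$ of dimension $d>0$.

For each complex point of $N$, choose a maximal torus $T'\supset T$ of automorphisms of the polystable variety.
Let $h'$ be its Hilbert function, and take a rational $\eps>0$ from Corollary~\ref{cor_stack}(3).
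There are countably many triples $(T',h',\eps)$.
For each of them, the semistable $T'$-Fano varieties form a stack $\fM'=[Z'/G']$, to which all our results apply.
It maps to $\fM$ by Corollary~\ref{cor_stack}(3), and this map preserves $\lambda(X/C)$.

Consider the preimages of $N$ in the open $\eps$-semistable loci of the $Z'$.
Together they cover $N(\bbC)$.
As $\bbC$ is uncountable, one of their irreducible components $W$ dominates $N$.
It is invariant, because $G'$ is connected.

Choose a smooth projective birational model $B\to N$ with a generically finite morphism $(\varphi_1,\dots,\varphi_d):B\to(\bbP^1)^d$.
The pullback $H$ of $\mathcal O(1,\dots,1)$ is nef, and $H^d>0$.
Apply Lemma~\ref{lem_degree} to the pullbacks of the $\varphi_i$ to $W$, with a common $W^\circ$.
Let $B^\circ\subset B$ be a dense open set which maps isomorphically to an open subset of $N$ contained in the image of $W^\circ$.

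Let $C\subset B$ be an irreducible curve meeting $B^\circ$.
After a finite cover, its generic point lifts to $W^\circ$.
By Proposition~\ref{prop_proper}, after a further cover this lift extends to a family in $\fM'$ over a complete curve.
The family induces the given map to $M$, since $M$ is separated.
So $H\cdot C\leq\beta''\lambda_g\cdot C$, with $\beta''>0$ independent of $C$.

Each class $\lambda_g^iH^{d-1-i}$ is a limit of positive multiples of general complete intersection curves.
Hence $\lambda_g^iH^{d-i}\leq\beta''\lambda_g^{i+1}H^{d-1-i}$ for $0\leq i<d$.
It follows that $\lambda_g^d\geq(\beta'')^{-d}H^d>0$.
\end{proof}

\section{Solitons and polynomial weights}\label{sec_solitons}

\subsection{Kähler-Ricci solitons}

\begin{proof}[Proof of Theorem~\ref{thm_KRS}]
A Kähler-Ricci soliton with vector field $\xi$ is a $g$-soliton for $g=e^{\langle\xi,\cdot\rangle}$.
Condition \eqref{eqn_centered} says that $\xi$ is a critical point of the strictly convex function $\xi\mapsto\int e^{\langle\xi,x\rangle}\dint\DHm$.
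So $h$ determines $\xi$.
By the correspondence recalled in the introduction, the varieties in the statement are the $g$-polystable ones, and Theorem~\ref{thm_main} applies.

The singular varieties form a closed substack of $\fM_g$, whose image in $M_g$ is closed.
A degeneration of a singular variety is singular.
So the complement of this image consists exactly of the smooth polystable varieties.
\end{proof}

\subsection{Varying the weight}

\begin{proof}[Proof of Theorem~\ref{thm_walls}]
We put the measures $x_j\,\dint\DHm$ in our list, where the $x_j$ are lattice coordinates.
This leaves only the normalized weights $g\geq b$ which satisfy \eqref{eqn_centered}.
One value of $\kappa$ works for all of them.
So all the $\fM_g$ lie in one $\fF_r$, and one $r'$ works in Proposition~\ref{prop_criterion}.

Take the list of Lemma~\ref{lem_list} for $r'$.
A variety $X\in\fF_r$ is $g$-semistable if and only if $\Fut_g(h_i)\geq0$ whenever $X\in C_i$.
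Now $\Fut_g(h_i)=\int g\,\dint\mu_i$, where $\mu_i$ is the pushforward to $P$ of the measure $-w\,\nu$ of the type $h_i$.
Its moments are rational, by the equivariant Riemann-Roch theorem.
This proves the first claim.

Given $g$, choose $b$ valid on a neighborhood of $g$ in $C^0(P)$.
Consider those equations $\int g'\dint\mu_i=0$ which $g$ satisfies.
They define a closed subspace of finite codimension in $C^0(P)$, so the polynomials it contains are dense in it.
In each degree the equations have rational coefficients, so rational polynomials are dense as well.
Any such polynomial close to $g$ is positive and gives the same signs as $g$.
\end{proof}

\subsection{A polynomial weight without a soliton}
The dependence on the weight is already visible on the blow-ups of quadrics of \cite{Del19}.
Delcroix found weights that destabilize a Kähler-Einstein member of this family \cite{Del24}.
Here a weight stabilizes a K-unstable member.

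\begin{prop}\label{prop_example}
The Fano manifold $\Bl_{Q^3}Q^5$ admits no Kähler-Ricci soliton.
It admits a $g$-soliton for a log-concave polynomial $g$ in one variable.
\end{prop}

\begin{proof}
Its connected automorphism group is isogenous to $\SO_5\times\SO_2$.
So a soliton vector field would be tangent to the central torus $T=\SO_2$.
We use the data of \cite[Sections~4.3 and~4.4.1]{Del19} with $n=7$.
The rescaled moment polytope is $\Delta=\{0\leq x\leq4,\ |y|\leq5-x\}$, the Duistermaat-Heckman density is $x^3$, and $y$ is the moment coordinate of $T$.
By \cite[Theorem~1.2]{DH}, a $g$-soliton exists for a smooth log-concave $g$ if and only if the barycenter $(\bar x,\bar y)$ of $\Delta$ for $g(y)x^3\dint x\,\dint y$ has $\bar y=0$ and $\bar x>3$.

For $g=e^{\xi y}$, the condition $\bar y=0$ forces $\xi=0$, and then
\[ \bar x=\frac{\int_0^4x^4(5-x)\dint x}{\int_0^4x^3(5-x)\dint x}=\frac{80}{27}<3. \]
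For $g=(26-y^2)^N$, we have $\bar y=0$ by symmetry.
As $N\to\infty$, the measure concentrates on $y=0$, so $\bar x$ tends to $\int_0^4x^4\dint x\big/\int_0^4x^3\dint x=\frac{16}5>3$.
\end{proof}

The November 2019 version of \cite{Del19} lists this manifold as Kähler-Einstein.
Its formula for the barycenter does give $\frac{80}{27}$, but the inequality that follows it should read $n^2-9n+16<0$, which fails for $n\geq7$.

\end{document}
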